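# The right complexity measure for locally private estimation of many functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax sup-norm error for estimating any $k$ linear functionals over any convex model under local privacy. At confidence $1-1/k$ or higher, the error equals a max–min–max modulus of continuity up to universal constants. This holds for every sample size and privacy level, for pure, approximate and Rényi privacy, and for fully interactive protocols. Logarithmically many rounds, in which each user speaks once, attain the optimum. For linear query workloads we identify the modulus with a *bracketing factorization norm* and give an optimal protocol based on semidefinite programming. Halfplane queries show that logarithmically many rounds are necessary.

## 1. Introduction

Duchi and Ruan [1] asked which quantity governs the difficulty of locally private estimation. For a single real functional they showed that it is a total variation modulus. Such two-point quantities miss the main cost of local privacy, which is that one channel must serve many functionals at once. We find the quantity that captures this cost.

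### Previous results

* **One functional.** Rohde and Steinberger [2] characterize the minimax rate for one linear functional over a convex model. This is the private analogue of the theory of Donoho–Liu [3] and Juditsky–Nemirovski [4].
* **Many functionals, no interaction.** Edmonds, Nikolov and Ullman [5] characterize the non-interactive sample complexity of $k$ linear queries by the approximate $\gamma_2$ norm. They treat small $\varepsilon$ and the model of all distributions. They lose a factor $\log k$ in sample size and $\log(1/\alpha)$ in the accuracy $\alpha$.
* **Sequential interaction.** Statistical query methods [6, 7, 8] give characterizations up to polynomial factors. The sharpest general bounds we know are those of Chen and Rakhlin [10]. They use a private version of the decision-estimation coefficient [9], which has the same max–min–max form as our modulus. Their upper and lower bounds on sample size differ by the logarithm of a covering number of the model or of the possible answers. For $k$ functionals this factor can be of order $k$.
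* **Full interaction.** Sharp bounds are known for particular problems [11, 12]. In general, full interaction can be exponentially stronger than sequential interaction [13].

### Setting

Let $\mathcal P$ be a convex set of distributions on a standard Borel space $\mathcal X$, dominated by a probability measure $\mu$. Let $\theta:\mathcal P\to\mathbb R^k$ be bounded and affine. There are $n$ users, holding i.i.d. samples from an unknown $P\in\mathcal P$.

Fix a continuous convex $\psi:[0,\infty)\to\mathbb R$ with $\psi(1)=0$, and a level $\beta\ge0$. Write $D_\psi$ for the associated $f$-divergence. A channel $Q$ is **private** if
$$D_\psi\big(Q(\cdot|x)\,\|\,Q(\cdot|x')\big)\le\beta\quad\text{for all }x,x'.$$
Taking $\psi(s)=(s-e^\varepsilon)_+$ gives $\varepsilon$-local differential privacy ($\varepsilon$-LDP) when $\beta=0$, and approximate LDP when $\beta>0$. Taking $\psi(s)=s^\gamma-1$ with $\gamma>1$ gives Rényi privacy. Privacy is preserved by post-processing and by mixing channels, whether or not the mixing coin is published.

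A **protocol** produces a transcript $T$ whose density given the data, with respect to a fixed $\sigma$-finite measure, has the form
$$\prod_{i=1}^n q_i(t,x_i). \tag{1}$$
This covers all blackboard protocols whose messages have densities. Users may speak repeatedly, in adaptive order, using public and private coins. The protocol is private if $x_i\mapsto T$ is private for every $i$ and every value of the other users' data.

In an **$R$-round sequential** protocol the users are split into $R$ batches. Each user speaks once, through a private channel determined by public coins and the messages of earlier batches. Such protocols are private. The case $R=1$ is called **non-interactive**.

Let $e_n(\delta)$ be the infimum of those $\alpha$ for which some private protocol and estimator satisfy
$$\Pr_P\big(\|\hat\theta-\theta(P)\|_\infty>\alpha\big)\le\delta\quad\text{for all }P\in\mathcal P.$$

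We also treat an instance-specific problem. For $\mathcal P_0\subseteq\mathcal P$, let $w_n(\delta;\mathcal P_0)$ be the infimum of those $w$ for which some private protocol outputs a box $C\subset\mathbb R^k$ with
$$\Pr_P(\theta(P)\notin C)\le\delta\quad(P\in\mathcal P),\qquad \Pr_P(\operatorname{diam}_\infty C>w)\le\delta\quad(P\in\mathcal P_0).$$
The box must be valid on the whole model and short on $\mathcal P_0$.

### Results

Write $H^2(p,q)=1-\int\sqrt{pq}$, and let $QP$ be the output law of $Q$ under $P$. Define
$$\omega_Q(r;P_0)=\sup\{\|\theta(P)-\theta(P_0)\|_\infty:\ P\in\mathcal P,\ H^2(QP,QP_0)\le r\},$$
$$\omega(r;\mathcal P_0)=\sup_{P_0\in\mathcal P_0}\ \inf_{Q\text{ private}}\omega_Q(r;P_0),\qquad \omega^{\rm ni}(r)=\inf_{Q\text{ private}}\ \sup_{P_0\in\mathcal P}\omega_Q(r;P_0).$$

**Theorem 1.** Let $n\ge1$ and $0<\delta\le1/8$, and let $\mathcal P_0\subseteq\mathcal P$ be nonempty and convex. Then
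$$\frac1{20}\,\omega\!\left(\frac{\log(1/\delta)}n;\mathcal P_0\right)\ \le\ w_n(\delta;\mathcal P_0)\ \le\ 1200\,\omega\!\left(\frac{\log(k/\delta)}n;\mathcal P_0\right).$$
The same bounds hold for $e_n(\delta)$, with $\mathcal P_0=\mathcal P$. The upper bounds use sequential protocols with $O(\log(k/\delta))$ rounds. If only non-interactive protocols are allowed, the bounds on $e_n(\delta)$ hold with $\omega^{\rm ni}$ in place of $\omega$.

We will see that $\omega(Kr;\mathcal P_0)\le K\omega(r;\mathcal P_0)$ for $K\ge1$. Hence, for $\delta\le\min(1/8,1/k)$,
$$e_n(\delta)\asymp\omega\big(\log(1/\delta)/n;\ \mathcal P\big).$$
The constants do not depend on the dimension, the model, the sample space or the notion of privacy. In particular, full interaction improves on sequential interaction by at most a constant factor in error. The gain over non-interactive protocols is exactly the gain from exchanging an infimum and a supremum. Taking $\mathcal P_0=\{P_0\}$ gives the complexity of a single instance.

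Next let $\mathcal X$ be finite, let $\mathcal P$ consist of all distributions, and let $\theta(P)=WP$ for a matrix $W\in\mathbb R^{k\times\mathcal X}$ with rows $W_j$. A **bracket of norm $\Gamma$** is a pair of matrices with $W^-\le W\le W^+$ entrywise and
$$W^\pm_{jx}=c_j^\pm+\langle v_j^\pm,a_x\rangle,\qquad \|a_x\|_2\le1,\quad\|v_j^\pm\|_2\le\Gamma .$$
Taking the infimum over all brackets, define
$$B(t;P)=\inf\Big\{\max_j\,(W_j^+-W_j^-)P+t\,\Gamma\Big\},\qquad B(t)=\sup_PB(t;P).$$
From now on $c$ and $C$ denote positive universal constants.

**Theorem 2.** Under $\varepsilon$-LDP with $0<\varepsilon\le1$, for all $r>0$ and all $P_0$,
$$\tfrac13B(\sqrt r/\varepsilon;P_0)\le\omega(r;\{P_0\})\le8B(\sqrt r/\varepsilon;P_0).$$
Consequently, for $\delta\le1/8$,
$$c\,B\!\left(\sqrt{\frac{\log(1/\delta)}{n\varepsilon^2}}\right)\le e_n(\delta)\le C\,B\!\left(\sqrt{\frac{\log(k/\delta)}{n\varepsilon^2}}\right).$$
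The upper bound is attained by a public-coin sequential protocol with $O(\log(k/\delta))$ rounds. Each user sends one bit, and each round solves one semidefinite program of size polynomial in $k$ and $|\mathcal X|$.

The approximate $\gamma_2$ norm of [5] corresponds to brackets that are narrow at every point. With interaction, a bracket need only be narrow on average under $P$, and it may depend on $P$. The difference can be exponential.

**Theorem 3.** Let the queries be the indicators of all halfplanes on the $N\times N$ grid, with $N\ge32$, so that $\log k\asymp\log N$. Consider error $1/10$ and failure probability $\delta\le1/8$, under $\varepsilon$-LDP with $0<\varepsilon\le1$.

1. $C\varepsilon^{-2}\log(N/\delta)$ users suffice, in $O(\log(N/\delta))$ rounds.
2. Every $R$-round sequential protocol needs at least $c\,N^{1/R}\varepsilon^{-2}\log(1/\delta)$ users.

At $\delta=1/k$, the optimal sample size therefore requires $\Theta(\log k)$ rounds. Exponential separations for $R=1$ were known for learning problems [6, 14], and halfplane-type matrices were known to have large approximate $\gamma_2$ norm [15]. Theorem 3 covers every number of rounds.

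### Method

The modulus provides a good channel only for someone who already knows $P_0$. Learning $P_0$ is what costs a covering number in earlier work. Our protocol never learns it.

Instead, a minimax argument produces, for any weighting of the $k$ coordinates, a single channel that yields valid confidence intervals. Under *every* distribution, most of these intervals are short. The analyst can see which intervals were long, and increases their weights in the next round.

Several ingredients are borrowed. The saddle-point construction of scores follows [4]. The second minimax step resembles exploration by optimization [17], and the reweighting follows boosting for queries [16]. The use of (1) is standard in communication complexity; see [11]. The duality behind brackets parallels that of sandwiching polynomials [21].

## 2. Preliminaries

We use the following minimax theorem [20]. Let $\mathcal U$ be a compact convex subset of a Hausdorff topological vector space, and let $\mathcal V$ be convex. If a real function $F(u,v)$ is convex and lower semicontinuous in $u$, and concave in $v$, then
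$$\min_u\sup_vF(u,v)=\sup_v\min_uF(u,v).$$
This applies, in the weak topology, whenever $\mathcal U$ is a closed bounded convex subset of a Hilbert space and $F$ is convex and norm-continuous in $u$.

By convexity of $H^2$, replacing $P$ with $(1-s)P_0+sP$ multiplies $H^2(QP,QP_0)$ by at most $s$. It multiplies $\theta(P)-\theta(P_0)$ by exactly $s$. Therefore
$$\|\theta(P)-\theta(P_0)\|_\infty\le\omega_Q(r;P_0)\,\max\{1,\ H^2(QP,QP_0)/r\}. \tag{2}$$
So multiplying $r$ by $K\ge1$ multiplies each of our moduli by at most $K$.

If an event has probability at least $3/4$ under $M$ and at most $\delta\le1/8$ under $M'$, data processing gives
$$\mathrm{KL}(M\|M')\ge\tfrac34\log(1/\delta)-\log2\ge\tfrac5{12}\log(1/\delta). \tag{3}$$

Finally, passing between a box and its center gives
$$\tfrac12w_n(\delta;\mathcal P)\le e_n(\delta)\le\tfrac12w_n(\delta/2;\mathcal P). \tag{4}$$

## 3. The lower bound in Theorem 1

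Fix $P_0\in\mathcal P_0$ and a private protocol that achieves width $w$. Let $M_P$ be the law of its transcript under $P$. Put $m_i^P(t)=\int q_i(t,x)\,dP(x)$. By (1), $M_P$ has density $\prod_i m_i^P$.

Let $Q_i$ be the channel that runs the protocol with its input in position $i$ and with the other inputs drawn independently from $P_0$. It is a mixture of private channels, so it is private. The law $Q_iP$ has density $m_i^P\prod_{l\ne i}m_l^{P_0}$. In particular $Q_iP_0=M_{P_0}$.

For $P\in\mathcal P$ let $P'=(P_0+P)/2$, which lies in $\mathcal P$. Then
$$\mathrm{KL}(M_{P_0}\|M_{P'})=\sum_i\mathbb E_{M_{P_0}}\log\frac{m_i^{P_0}(T)}{m_i^{P'}(T)}=\sum_i\mathrm{KL}(Q_iP_0\|Q_iP'). \tag{5}$$
Each logarithm is at most $\log 2$, so the expectations are well defined. For any densities $p,q$,
$$\mathrm{KL}\Big(p\,\Big\|\,\frac{p+q}2\Big)\le\chi^2\Big(p\,\Big\|\,\frac{p+q}2\Big)=\int\frac{(p-q)^2}{2(p+q)}\le\int(\sqrt p-\sqrt q)^2=2H^2(p,q).$$

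Let $\bar Q$ publish a uniformly random index $i$ and then apply $Q_i$. This channel is private and does not depend on $P$. The last two displays give
$$\mathrm{KL}(M_{P_0}\|M_{P'})\le2nH^2(\bar QP_0,\bar QP).$$

Set $r=\log(1/\delta)/(5n)$, and suppose that $\omega_{\bar Q}(r;P_0)>2w$. Then some $P\in\mathcal P$ has
$$\|\theta(P')-\theta(P_0)\|_\infty>w\quad\text{and}\quad \mathrm{KL}(M_{P_0}\|M_{P'})\le\tfrac25\log(1/\delta).$$
Consider the event that the output box contains $\theta(P_0)$ and has diameter at most $w$. It has probability at least $1-2\delta\ge3/4$ under $P_0$. On this event the box misses $\theta(P')$, so the event has probability at most $\delta$ under $P'$. This contradicts (3).

Thus $w\ge\frac12\omega_{\bar Q}(r;P_0)$. Taking the supremum over $P_0$ and using (2),
$$w_n(\delta;\mathcal P_0)\ge\tfrac1{10}\,\omega(\log(1/\delta)/n;\mathcal P_0).$$
The bound for $e_n$ follows from (4).

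For a non-interactive protocol, let $Q_i$ instead output the public coins and user $i$'s message. The two ends of (5) are then equal by the usual tensorization identity. Now $\bar Q$ does not depend on $P_0$ either, and the same argument gives the bound with $\omega^{\rm ni}$. ∎

## 4. The upper bound in Theorem 1

Fix $r\in(0,1]$ and $a>\omega(r;\mathcal P_0)$. Put $\lambda=2r/a$ and $\tau=\log(1/r)$. Let $G$ be the finite set of integer multiples of $r$ with absolute value at most $2\tau+5r+\lambda\sup_P\|\theta(P)\|_\infty$.

A **score channel** is a private channel $S$ with output $(U_j,L_j)_{j\le k}\in G^{2k}$ such that
$$\mathbb E_{SP}\,e^{\lambda\theta_j(P)-U_j}\le1,\qquad\mathbb E_{SP}\,e^{L_j-\lambda\theta_j(P)}\le1\qquad(P\in\mathcal P,\ j\le k). \tag{6}$$
Thus $U_j$ and $L_j$ are upper and lower estimates of $\lambda\theta_j(P)$, valid on the whole model. We measure the gap between them by
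$$g_j(S,P)=\mathbb E_{SP}\,e^{(U_j-L_j)/2}.$$
By Jensen's inequality, (6) implies $\mathbb EU_j\ge\lambda\theta_j(P)\ge\mathbb EL_j$. Hence $g_j(S,P)\ge1$.

### 4.1 A channel for a known instance

**Lemma 4.** For every $P_0\in\mathcal P_0$ there is a score channel $S$ with $g_j(S,P_0)\le e^{5r}$ for all $j$.

*Proof.* Choose a private $Q$ with $\omega_Q(r;P_0)\le a$. Fix $\phi\in\{\pm\theta_1,\dots,\pm\theta_k\}$. On the set $\mathcal U=\{u\in L^2(Q\mu):|u|\le\tau\}$ define
$$F(u,P)=\log\mathbb E_{QP_0}e^u+\log\mathbb E_{QP}e^{-u}+\lambda(\phi(P)-\phi(P_0)).$$
This is convex in $u$ and concave in $P$. It is norm-continuous in $u$, by bounded convergence and $QP\ll Q\mu$.

Given $P$, let $p,p_0$ be the densities of $QP,QP_0$, and write $H^2=H^2(p,p_0)$. Let $u$ be $\frac12\log(p/p_0)$ clipped to $[-\tau,\tau]$, with $u=0$ where both densities vanish. Then
$$p_0e^u\le\sqrt{pp_0}+rp_0,\qquad pe^{-u}\le\sqrt{pp_0}+rp.$$
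By (2), the last term of $F$ is at most $2r+2H^2$. Hence
$$F(u,P)\le2\log(1-H^2+r)+2r+2H^2\le4r.$$
By the minimax theorem, a single $u\in\mathcal U$ satisfies $F(u,P)\le4r$ for all $P\in\mathcal P$.

Let $V_\phi$ be $u-\log\mathbb E_{QP_0}e^u+\lambda\phi(P_0)+4r$, rounded up to a multiple of $r$. It takes values in $G$ and satisfies
$$\mathbb E_{QP}\,e^{\lambda\phi(P)-V_\phi}\le1\quad(P\in\mathcal P),\qquad\mathbb E_{QP_0}e^{V_\phi}\le e^{\lambda\phi(P_0)+5r}.$$
Set $U_j=V_{\theta_j}$ and $L_j=-V_{-\theta_j}$. All of these are functions of one output of $Q$, so together they form a private channel, and (6) holds. By Cauchy–Schwarz,
$$g_j(S,P_0)\le\big(\mathbb E_{QP_0}e^{U_j}\cdot\mathbb E_{QP_0}e^{-L_j}\big)^{1/2}\le e^{5r}.\qquad∎$$

### 4.2 Removing knowledge of the instance

**Lemma 5.** For every probability vector $\nu$ on $\{1,\dots,k\}$ there is a score channel $S_\nu$ with
$$\sum_j\nu_j\,g_j(S_\nu,P)\le e^{5r}\quad\text{for all }P\in\mathcal P_0.$$

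*Proof.* Regard a score channel as a function from $\mathcal X$ to the probability simplex on $G^{2k}$. The score channels then form a bounded convex subset of vector-valued $L^2(\mu)$.

This subset is closed. An $L^2$-convergent sequence has a subsequence that converges pointwise on a set $\mathcal X_0$ of full measure. Since $D_\psi$ is lower semicontinuous on a finite alphabet, the limit satisfies the privacy constraint for all $x,x'\in\mathcal X_0$. Outside $\mathcal X_0$, give it the value it takes at one fixed point of $\mathcal X_0$. The result is private, and (6) passes to the limit by bounded convergence.

The function $\sum_j\nu_jg_j(S,P)$ is affine and continuous in $S$, and affine in $P$. By Lemma 4, its minimum over $S$ is at most $e^{5r}$ for each $P\in\mathcal P_0$. Since $\mathcal P_0$ is convex, the minimax theorem finishes the proof. ∎

### 4.3 From most coordinates to all coordinates

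Intervals below may be empty, in which case their length is zero.

**Lemma 6.** Suppose that for every probability vector $\nu$ there are a number $w_\nu\le w$ and a one-round protocol on $m$ users whose output intervals $I_1,\dots,I_k$ satisfy:

* (i) $\Pr_P(\theta_j(P)\notin I_j)\le1/10$ for all $j$ and all $P\in\mathcal P$;
* (ii) $\sum_j\nu_j\Pr_P(|I_j|>w_\nu)\le1/10$ for all $P\in\mathcal P_0$.

Let $R=\lceil8\log(k/\delta)\rceil$. Then $w_{Rm}(\delta;\mathcal P_0)\le w$, by an $R$-round sequential protocol.

*Proof.* Call coordinate $j$ *wide* in a round with weights $\nu$ if $|I_j|>w_\nu$. Let $N_{t,j}$ count the rounds up to $t$ in which $j$ is wide. In round $t$, use fresh users and the weights $\nu_j\propto2^{N_{t-1,j}}$. Let $C_j$ be the convex hull of the points that lie in more than $2R/3$ of the $R$ intervals for coordinate $j$. Output $\prod_jC_j$.

*Coverage.* Let $P\in\mathcal P$, and let $K_j$ count the rounds whose $j$th interval misses $\theta_j(P)$. Applying (i) conditionally on the past gives $\mathbb E2^{K_j}\le1.1^R$. Therefore
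$$\Pr\big(\max_jK_j\ge R/3\big)\le k\,(1.1\cdot2^{-1/3})^R\le ke^{-R/8}\le\delta.$$
Outside this event, $\theta_j(P)\in C_j$ for every $j$.

*Width.* Let $P\in\mathcal P_0$ and $\Phi_t=\sum_j2^{N_{t,j}}$. Then
$$\Phi_t=\Phi_{t-1}\Big(1+\sum_j\nu_j\mathbf 1\{j\text{ is wide in round }t\}\Big).$$
By (ii), $\mathbb E\Phi_R\le k\cdot1.1^R$. As before, $\max_jN_{R,j}<R/3$ with probability at least $1-\delta$.

Two points that each lie in more than $2R/3$ intervals share more than $R/3$ of them. One shared interval is then not wide, so the points are within $w$ of each other. Hence $|C_j|\le w$ for every $j$. ∎

### 4.4 Completing the proof

Put $\ell=\log(k/\delta)$ and $R=\lceil8\ell\rceil\le9\ell$.

If $n<R$, output the smallest box containing $\theta(\mathcal P)$. Since $H^2\le1$ always, its diameter is at most $2\omega(1;\mathcal P_0)\le18\,\omega(\ell/n;\mathcal P_0)$.

Otherwise take $m=\lfloor n/R\rfloor$ and $r=1/m\le18\ell/n$. Then $m\lambda=2/a$. Given $\nu$, let $m$ users apply $S_\nu$, and let $\bar U_j,\bar L_j$ be the sums of their scores. Set
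$$I_j=\Big[\tfrac a2(\bar L_j-3),\ \tfrac a2(\bar U_j+3)\Big].$$
By (6), independence and Markov's inequality, $I_j$ misses $\theta_j(P)$ with probability at most $2e^{-3}<1/10$. This is (i).

For (ii), let $P\in\mathcal P_0$, and write $D_j=\bar U_j-\bar L_j$ and $g_j=g_j(S_\nu,P)$. Since $g_j\ge1$,
$$\mathbb E(D_j)_+\le2\,\mathbb E\log(1+e^{D_j/2})\le2\log(1+g_j^m)\le2\log2+2m\log g_j.$$
Lemma 5 and Jensen's inequality give $\sum_j\nu_j\log g_j\le5/m$. Hence $\sum_j\nu_j\mathbb E(D_j)_+\le12$, and so $\sum_j\nu_j\Pr(D_j>120)\le1/10$. This is (ii) with $w_\nu=63a$.

Apply Lemma 6 and let $a$ decrease to $\omega(r;\mathcal P_0)$. We get
$$w_n(\delta;\mathcal P_0)\le63\cdot18\;\omega(\ell/n;\mathcal P_0).$$
The bound for $e_n$ follows from (4), since $\log(2k/\delta)\le2\ell$.

For the non-interactive statement, take $\mathcal P_0=\mathcal P$ and $a>\omega^{\rm ni}(r)$. Fix one private $Q$ with $\omega_Q(r;P_0)\le a$ for all $P_0$. Every channel built in Lemma 4 can now be taken to be a post-processing of this $Q$. In Lemma 5, optimize only over post-processing kernels satisfying (6). These form a closed bounded convex subset of vector-valued $L^2(Q\mu)$, so the proof still applies. All users can then send their output of $Q$ at once, and the analyst simulates the rounds. This completes the proof of Theorem 1. ∎

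## 5. Linear queries: proof of Theorem 2

### 5.1 From channels to brackets

Fix $P_0$ and an $\varepsilon$-LDP channel $Q$. Write $\omega_Q=\omega_Q(r;P_0)$ and $t=\sqrt r/\varepsilon$. The density $q_x=dQ(\cdot|x)/d(QP_0)$ takes values in $[e^{-\varepsilon},e^\varepsilon]$. Define
$$a_x=\frac{q_x-1}{e^\varepsilon-1}\in L^2(QP_0),\qquad AP=\sum_xP(x)a_x.$$
Then $\|a_x\|\le1$ and $AP_0=0$. With $q_P=\sum_xP(x)q_x$,
$$H^2(QP,QP_0)=\frac12\int\frac{(q_P-1)^2}{(1+\sqrt{q_P})^2}\,d(QP_0)\le\frac{(e^\varepsilon-1)^2}{2(1+e^{-1/2})^2}\|AP\|^2\le\varepsilon^2\|AP\|^2.$$
So $\|AP\|\le t$ implies $\|W(P-P_0)\|_\infty\le\omega_Q$. Scaling along the segment from $P_0$ to $P$ gives, for every $P$ and $j$,
$$W_j(P-P_0)-(\omega_Q/t)\|AP\|\le\omega_Q.$$

The left side is the minimum of $W_j(P-P_0)-\langle v,AP\rangle$ over $\|v\|\le\omega_Q/t$. By the minimax theorem, one vector $v_j^+$ in this ball works for all $P$. Taking $P$ to be a point mass shows that
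$$W_{jx}\le W_jP_0+\omega_Q+\langle v_j^+,a_x\rangle=:W_{jx}^+.$$
Moreover $W_j^+P_0=W_jP_0+\omega_Q$. The same argument applied to $-W$ gives $W^-$.

This bracket has gap $2\omega_Q$ under $P_0$ and norm $\omega_Q/t$. Hence $B(t;P_0)\le3\omega_Q$.

### 5.2 From brackets to channels

Take a bracket of norm $\Gamma$. By adding a coordinate on which all $v_j^\pm$ vanish, we may assume $\|a_x\|=1$.

We use a public-coin form of the mechanism of Duchi, Jordan and Wainwright [18]. Publish a standard Gaussian vector $Z$. A user holding $x$ sends a bit $b\in\{\pm1\}$ with conditional mean $\kappa\operatorname{sign}\langle Z,a_x\rangle$, where $\kappa=\tanh(\varepsilon/2)\ge0.46\,\varepsilon$. This channel $Q$ is $\varepsilon$-LDP. The statistic $h_v=\sqrt{\pi/2}\;b\langle v,Z\rangle/\kappa$ satisfies
$$\mathbb E[h_v\mid x]=\langle v,a_x\rangle,\qquad\mathbb E[h_v^2\mid x]\le7.5\,\|v\|^2/\varepsilon^2. \tag{7}$$

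Suppose $H^2(QP,QP_0)\le r$, and let $p,p_0$ be the two densities. By Cauchy–Schwarz and (7),
$$|W_j^\pm(P-P_0)|\le\Big(\int h_{v_j^\pm}^2(\sqrt p+\sqrt{p_0})^2\Big)^{1/2}\sqrt{2r}\le\sqrt{60}\;\Gamma t.$$
Since $W^-\le W\le W^+$, it follows that
$$|W_j(P-P_0)|\le(W_j^+-W_j^-)P_0+8\Gamma t.$$
Thus $\omega(r;\{P_0\})\le8B(t;P_0)$. The bounds on $e_n(\delta)$ now follow from Theorem 1.

### 5.3 The one-bit protocol

Take $R$ and $m$ as in §4.4; the case $n<R$ needs no messages. Now set $t=1/(\varepsilon\sqrt m)$. Given $\nu$, solve
$$b_\nu=\min_{\text{brackets}}\Big\{\max_x\sum_j\nu_j(W_{jx}^+-W_{jx}^-)+t\,\Gamma\Big\}. \tag{8}$$
The norm constraint says that the stacked matrix $(W^\pm_{jx}-c_j^\pm)$ is the off-diagonal block of a positive semidefinite matrix whose diagonal entries are at most $\Gamma$. So (8) is a semidefinite program. Its minimum is attained, because $\Gamma$ and the offsets can be restricted to bounded ranges.

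The maximum over $x$ equals a maximum over distributions $P$. The minimax theorem therefore gives
$$b_\nu=\max_P\ \inf_{\text{brackets}}\Big\{\sum_j\nu_j(W_j^+-W_j^-)P+t\,\Gamma\Big\}\le B(t).$$

Let $m$ users apply the channel of §5.2 for an optimal bracket. By (7), we obtain unbiased estimates $\widehat W_j^\pm$ of $W_j^\pm P$ with variance at most $7.5\,\Gamma^2t^2$. Set
$$I_j=[\widehat W_j^--13\Gamma t,\ \widehat W_j^++13\Gamma t].$$
By Chebyshev's inequality, $I_j$ misses $W_jP$ with probability at most $15/169<1/10$. Also
$$\mathbb E|I_j|\le(W_j^+-W_j^-)P+32\,\Gamma t,$$
so $\sum_j\nu_j\mathbb E|I_j|\le32b_\nu$.

Lemma 6 applies with $w_\nu=320b_\nu\le320B(t)$. Since $B(Kt)\le KB(t)$ for $K\ge1$, inequality (4) gives the stated error. ∎

## 6. Halfplanes: proof of Theorem 3

### 6.1 Upper bound

We use the weighted cutting theorem [19]. Given finitely many lines with nonnegative weights summing to one, and $\alpha\in(0,1]$, the plane can be covered by $O(\alpha^{-2})$ possibly unbounded triangles such that the lines meeting the interior of any one triangle have total weight at most $\alpha$.

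Fix $P$. Associate with each grid point $(x,y)$ the line $\{(a,b):ax+b=y\}$, with weight $P(x,y)$, and take a cutting. Each query agrees on the grid with $\mathbf 1\{y\le ax+b\}$, or with its complement, for an open set of pairs $(a,b)$. Assign the query to a triangle whose interior contains such a pair.

Queries of the same type assigned to the same triangle agree at every grid point whose line misses that triangle's interior. At those points put $W^+=W^-=W$. At the other points put $W^+=1$ and $W^-=0$. Each row then has gap at most $\alpha$ under $P$.

The matrices $W^\pm$ have only $D=O(\alpha^{-2})$ distinct rows, all with entries in $\{0,1\}$. Let $a_x$ list the values of these rows at $x$, divided by $\sqrt D$. This exhibits a bracket of norm $\sqrt D$.

Hence $B(t)\le\alpha+Ct/\alpha$, and so $B(t)\le C\sqrt t$ for $t\le1$. Part 1 follows from Theorem 2.

### 6.2 A smoothing lemma

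For $\zeta=(a,b)$, write $\mathcal Rf(\zeta)=\int_0^1f(x,ax+b)\,dx$.

**Lemma 7.** Let $f:[0,1]\times\mathbb R\to[-1,1]$ be Borel. Divide an axis-parallel square $S\subset\mathbb R^2$ into $M^2$ equal subsquares. Let $\zeta$ be uniform on $S$, and let $S'$ be the subsquare containing it. Then
$$\mathbb E\operatorname{Var}(\mathcal Rf(\zeta)\mid S')\le32\pi/M.$$

*Proof.* If $S=(a_0,b_0)+\sigma[0,1]^2$, replace $f$ with $f(x,a_0x+b_0+\sigma y)$. This reduces to $S=[0,1]^2$. We may then set $f=0$ for $y\notin[0,2]$, so that $\|f\|_2^2\le2$.

For a bounded, compactly supported $g$, let $\hat g(x,\xi)$ be its Fourier transform in $y$. The Fourier transform of $\mathcal Rg(a,b)$ in $b$ is $\int_0^1\hat g(x,\xi)e^{2\pi i\xi ax}dx$. Plancherel's theorem in $b$ and then in $a$ gives the classical identity
$$\|\mathcal Rg\|_{L^2(\mathbb R^2)}^2=\iint\frac{|\hat g(x,\xi)|^2}{|\xi|}\,dx\,d\xi.$$

Apply this to $g(x,y)=f(x,y+h_1x+h_2)-f(x,y)$, where $\|h\|_\infty\le1/M$. Since $|e^{is}-1|^2\le2|s|$, we have $|\hat g|^2\le(8\pi|\xi|/M)|\hat f|^2$. Hence
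$$\|\mathcal Rf(\cdot+h)-\mathcal Rf\|_2^2\le16\pi/M.$$
The expected conditional variance is therefore
$$\frac{M^2}2\sum_{S'}\iint_{S'\times S'}|\mathcal Rf(\zeta)-\mathcal Rf(\zeta')|^2\,d\zeta\,d\zeta'\le\frac{M^2}2\cdot\frac4{M^2}\cdot\frac{16\pi}M.\qquad∎$$

### 6.3 Lower bound

For $\zeta=(a,b)\in[0,1)^2$, draw $x$ uniformly from $[0,1)$ and put $y=ax+b$. Let $P_\zeta$ be the law of
$$(\tilde x,\tilde y)=\big(\lfloor Nx\rfloor/N,\ 2\lfloor Ny/2\rfloor/N\big).$$
This is a distribution on an affine copy of the $N\times N$ grid.

**Accurate answers locate $\zeta$.** Rounding changes $y-ax-b$ by at most $2/N$. So the strip $\{|\tilde y-a\tilde x-b|\le2/N\}$ has $P_\zeta$-mass one.

Suppose one answer vector is $1/10$-accurate for both $P_\zeta$ and $P_{\zeta'}$, where $\zeta'=(a',b')$. A strip is a difference of two halfplanes, so this strip has $P_{\zeta'}$-mass at least $6/10$. Thus $|(a'-a)x+(b'-b)|\le4/N$ on a subinterval of $[0,1]$ of length more than $1/2$. This forces $\|\zeta-\zeta'\|_\infty\le16/N$.

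Each answer vector is therefore accurate on a set of parameters of area at most $(16/N)^2$.

**A comparison experiment.** Let $M=\lfloor(N/32)^{1/R}\rfloor\ge N^{1/R}/64$, and draw $\zeta$ uniformly. Let $S_j$ be the square containing $\zeta$ in the regular partition of $[0,1)^2$ with side $M^{-j}$. Write $P_S$ for the average of $P_\zeta$ over a square $S$.

We compare two joint laws of $\zeta$ and the transcript:

* under $\mathbf M$, all users draw independently from $P_\zeta$;
* under $\mathbf H$, the users in round $j$ draw independently from $P_{S_j}$.

Under $\mathbf H$, given $S_j$ and the transcript through round $j$, the parameter $\zeta$ is uniform on $S_j$. So the output is accurate for $P_\zeta$ with probability at most $(16/N)^2M^{2R}\le1/4$. Under $\mathbf M$ it is inaccurate with probability at most $\delta$. By (3),
$$\mathrm{KL}(\mathbf H\|\mathbf M)\ge\tfrac5{12}\log(1/\delta). \tag{9}$$

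**Bounding the divergence.** Let $Q$ be an $\varepsilon$-LDP channel, and let $\rho$ be its output law at one fixed input. Its density with respect to $\rho$ has the form $1+(e^\varepsilon-1)f_z(\cdot)$ with $|f_z|\le1$, and is at least $e^{-\varepsilon}$. Bounding KL by $\chi^2$ gives
$$\mathrm{KL}(QP\|QP')\le8.1\,\varepsilon^2\int(\mathbb E_Pf_z-\mathbb E_{P'}f_z)^2\,d\rho(z). \tag{10}$$

Consider a user in round $j$. Under $\mathbf H$, condition on $S_{j-1}$, the public coins and the earlier rounds. The user's channel $Q$ is then fixed, and $\zeta$ is uniform on $S_{j-1}$. Apply Lemma 7 to $f_z$ composed with rounding. Together with (10), this gives
$$\mathbb E\,\mathrm{KL}(QP_{S_j}\|QP_\zeta)\le8.1\,\varepsilon^2\cdot32\pi/M\le820\,\varepsilon^2/M.$$
By the chain rule, $\mathrm{KL}(\mathbf H\|\mathbf M)\le820\,n\varepsilon^2/M$. Comparing with (9) proves part 2. ∎

## 7. Limits of the characterization

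**Constant confidence.** For fixed $\delta$, the two bounds in Theorem 1 differ by a factor of order $\log k$ in sample size. Neither bound can be improved in general.

Repeating one functional $k$ times changes neither the error nor the modulus, so $\log k$ cannot be added to the lower bound. For halfplanes, $B(t)\le C\sqrt t$ uniformly in $N$. Yet accurate answers identify a point mass on the grid. Under $\varepsilon$-LDP, identity (5) holds for every pair of distributions, and (10) bounds it by $O(n\varepsilon^2)$. Fano's inequality then forces $n\ge c\,\varepsilon^{-2}\log N$. So $\log k$ cannot be removed from the upper bound.

**Simultaneous attainment.** Duchi and Ruan ask for procedures that attain the local complexity at all instances at once. Theorem 1 attains the worst local complexity on any prescribed convex set $\mathcal P_0$. Convexity cannot be dropped, even for $k=1$, as the parity example of [6] shows.

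Let $P_v$ have density $1+\chi_v$ on $\{\pm1\}^d$, where $\chi_v$ ranges over the nonconstant characters. Let $\mathcal P$ be their convex hull. Define $\theta$ by affine extension from values $\theta(P_v)\in\{\pm1\}$, split as evenly as possible. For every $P\in\mathcal P$,
$$|\theta(P)-\theta(P_v)|\le2\,|\mathbb E_P\chi_v-\mathbb E_{P_v}\chi_v|.$$
Under $\varepsilon$-LDP with $\varepsilon\le1$, randomized response on $\chi_v$ therefore gives $\omega(r;\{P_v\})\le C\sqrt r/\varepsilon$.

On the other hand, (5), (10) and Parseval's identity show that $\mathrm{KL}(M_{\rm unif}\|M_{P_v})$ is $O(n\varepsilon^22^{-d})$ on average over $v$. So no single protocol determines the sign of $\theta(P_v)$ for all $v$ unless $n\ge c\,2^d/\varepsilon^2$.

Nonlinear functionals and nonconvex models are outside the scope of our theorems.
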